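\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Ideals in exact groupoid $C^*$-algebras]{The ideal structure of exact $C^*$-algebras of \'etale groupoids}
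\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all ideals of the reduced $C^*$-algebra of a locally compact Hausdorff \'etale groupoid, assuming only that this algebra is exact. They correspond bijectively to the invariant upper semicontinuous families of ideals in the reduced $C^*$-algebras of the isotropy groups. This identifies the unspecified ideal in the parametrisation by triples due to Brix, Carlsen and Sims. For second-countable groupoids we also prove that every primitive ideal is induced from an isotropy group. We show that exactness of the algebra is equivalent to amenability at infinity, and to the validity of our description for all actions of the groupoid; inner-exactness is not sufficient. Finally, we obtain an obstruction ideal without any hypothesis of joint effectiveness.
\end{abstract}

\maketitle

\section{Introduction}

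Our aim is to determine the lattice of ideals of the reduced $C^*$-algebra $C^*_r(G)$ of a locally compact Hausdorff \'etale groupoid $G$ in terms of the isotropy groups of $G$. We do this whenever $C^*_r(G)$ is exact. That covers all amenable groupoids, and all crossed products $C_0(X)\rtimes_r\Gamma$ by exact groups, such as linear or hyperbolic groups, whatever the action and the stabilisers.

We start from the work of Brix, Carlsen and Sims \cite{BCS}. For inner-exact $G$, they trap each ideal between the dynamical ideals of two open invariant sets $U\subseteq V$ of units. They deduce that ideals correspond to triples $(U,V,J)$, where $J$ is an ideal of $C^*_r(G|_{V\setminus U})$ that has full support and contains no nonzero function on the unit space \cite[Theorem~3.7]{BCS}. Their theorem does not say what the possible ideals $J$ are.

One expects $J$ to come from isotropy. For amenable second-countable groupoids, every primitive ideal is induced from an isotropy group. This is the Effros--Hahn conjecture, proved by Sauvageot and by Gootman and Rosenberg for group actions \cite{Sau,GR}, and by Ionescu and Williams, following Renault, for groupoids \cite{Ren,IW}. Christensen and Neshveyev \cite{CN24} attach to each ideal $I$ a family of ideals $I_x$ in $C^*$-algebras of the isotropy groups, and ask when this family determines $I$. They show that it does for amenable second-countable groupoids; see \cite{GH} for the non-Hausdorff case. Without amenability, the descriptions of all ideals that we know of restrict the isotropy, as in \cite{Sie,BL,CN24,KKLRU}. A second problem is to decide which families occur or, what amounts to the same, to find the topology of the primitive ideal space. For amenable second-countable groupoids, Christensen and Neshveyev solved it when the isotropy groups have local polynomial growth, and in some further cases \cite{CN25,CN26}. They note in \cite{CN26} that a general solution is missing even for this class.

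We solve both problems for all $G$ such that $C^*_r(G)$ is exact (Theorem~\ref{thm:main}). The map $I\mapsto(I_x)_x$ is a bijection from the ideals of $C^*_r(G)$ onto the conjugation-invariant families of ideals $J_x\lhd C^*_r(G^x_x)$ for which
\[
 x\longmapsto\big\|f|_{G^x_x}+J_x\big\|
\]
is upper semicontinuous for every $f\in C_c(G)$. No countability is needed. When $G$ is second-countable, every primitive ideal is induced, and Corollary~\ref{cor:topology} describes the topology of the primitive ideal space. The sets $U$ and $V$ of \cite{BCS} record where $I_x$ is everything and where it is nonzero, and the remaining fibres determine $J$.

The first step is to turn exactness into a geometric property. For groups this is due to Ozawa \cite{Oz}, and for uniform Roe algebras to Sako \cite{Sako}. Anantharaman-Delaroche \cite{AD} showed that exactness of $C^*_r(G)$ implies amenability at infinity when $G$ is second-countable and inner amenable, and asked about the general case. Not all \'etale groupoids are inner amenable \cite{BK}. We prove the implication without that hypothesis; we do not consider the strong form of amenability at infinity. The second step is to make approximately invariant measures commute with the isotropy. Here we were guided by Zimmer's theorem that amenability passes to Mackey ranges \cite{Zim}.

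Our hypothesis is stronger than the inner-exactness used in \cite{BCS}, and some strengthening is unavoidable. We give an inner-exact groupoid in which distinct ideals have the same isotropy fibres. Moreover, ideals are determined by their fibres for all actions of $G$ if and only if $C^*_r(G)$ is exact (Theorem~\ref{thm:converse}). We also return to the obstruction ideal of \cite{AL,BCS}, and remove the assumption that $G$ is jointly effective where it is effective (Theorem~\ref{thm:obstruction}).

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:exact} extracts approximately invariant measures from exactness. The classification and its converse are proved in Section~\ref{sec:ideals}. Section~\ref{sec:obstruction} treats the obstruction ideal, and Section~\ref{sec:examples} contains two examples that mark the limits of the results.

\section{Preliminaries}\label{sec:prelim}

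\subsection{Groupoids and exactness}
Throughout, $G$ is a locally compact Hausdorff \'etale groupoid, $X=G^{(0)}$ and $A=C^*_r(G)$. We write $G^x_x$ for the isotropy group at $x$ and $\I(G)$ for the union of these groups. Ideals are closed and two-sided. We let $A$ act faithfully on $\ell^2(G)$ by $f\delta_\gamma=\sum_{\alpha\in G_{r(\gamma)}}f(\alpha)\delta_{\alpha\gamma}$, and write $j\colon A\to C_0(G)$ for the injective contraction extending the identity on $C_c(G)$.

For an open invariant $U\subseteq X$, let $A_U$ be the \emph{dynamical ideal} generated by $C_0(U)$. The groupoid is \emph{inner-exact} if $A_U$ is always the kernel of the restriction map $A\to C^*_r(G|_{X\setminus U})$. An ideal $I$ is \emph{purely non-dynamical} if $I\cap C_0(X)=0$. The sandwich sets of $I$ \cite[Lemma~3.4]{BCS} are the open invariant sets
\begin{align*}
 U_I&=\{x\in X: f(x)\ne0\text{ for some }f\in I\cap C_0(X)\},\\
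 V_I&=\{x\in X: j(a)(x)\ne0\text{ for some }a\in I\}.
\end{align*}
Every element of $j(I)$ vanishes off $G|_{V_I}$.

We use the following facts from \cite{BO}. Subalgebras of nuclear $C^*$-algebras are exact, and if $A\subseteq B(H)$ is exact, then the inclusion is a point-norm limit of compositions of completely positive contractions $A\to M_d\to B(H)$ (Section~2.3 and Theorem~3.9.1). An amenable \'etale groupoid has nuclear reduced $C^*$-algebra (Theorem~5.6.18). For an amenable action of a discrete group on a compact space, the full and reduced crossed products agree and are nuclear (Theorem~4.3.4).

\subsection{Isotropy fibres}
Compression to $\ell^2(G^x_x)$ defines a completely positive contraction $\theta_x\colon A\to C^*_r(G^x_x)$ with dense range, and $\theta_x(f)=f|_{G^x_x}$ for $f\in C_c(G)$. If $f\in C_c(G)$ is supported in a bisection containing $\gamma$, then
\begin{equation}\label{eq:conj}
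 \theta_{s(\gamma)}(f^*af)=|f(\gamma)|^2\,\gamma^{-1}\theta_{r(\gamma)}(a)\gamma\qquad(a\in A).
\end{equation}
If also $\gamma\in G^x_x$, then $\theta_x(fa)=f(\gamma)\gamma\theta_x(a)$, and similarly on the right. Hence the closure $I_x$ of $\theta_x(I)$ is an ideal for each ideal $I$ of $A$. Following \cite{CN24}, we call it the \emph{isotropy fibre} of $I$ at $x$. That paper uses a possibly larger norm on $\C G^x_x$; the two norms agree when $A$ is exact, by Lemma~\ref{lem:fibres} below.

\begin{definition}
A family $\J=(J_x)_{x\in X}$ of ideals $J_x\lhd C^*_r(G^x_x)$ is \emph{invariant} if $\gamma^{-1}J_{r(\gamma)}\gamma=J_{s(\gamma)}$ for all $\gamma\in G$. It is \emph{upper semicontinuous} if $x\mapsto\|\theta_x(f)+J_x\|$ is upper semicontinuous for every $f\in C_c(G)$.
\end{definition}

By \eqref{eq:conj}, the fibres of an ideal form an invariant family. For an invariant family $\J$, put
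\[
 I(\J)=\{a\in A:\theta_x(a^*a)\in J_x\text{ for all }x\in X\}.
\]
This is a closed left ideal, and a right ideal by \eqref{eq:conj}. Since $\theta_x(a)^*\theta_x(a)\le\theta_x(a^*a)$, it is the largest ideal whose fibres are contained in the $J_x$. Similarly, for $Q\lhd C^*_r(G^x_x)$, the \emph{induced ideal}
\[
 \Ind_xQ=\{a\in A:\theta_x(bac)\in Q\text{ for all }b,c\in A\}
\]
is the largest ideal whose fibre at $x$ is contained in $Q$. It is primitive if $Q$ is; see \cite[Section~1.1]{CN25}.

\subsection{The bidual}
We regard the bidual of a subalgebra or ideal as a subalgebra of the ambient bidual, and extend functionals normally. For an ideal $I$, let $e_I$ be the central projection with $I^{**}=e_IA^{**}$. Bounded Borel functions on $X$ define elements of $C_0(X)^{**}$.

A \emph{slice} is a Borel subset of an open bisection. For an open bisection $V$, let $v_V\in A^{**}$ be the strong limit of the increasing net $C_c(V,[0,1])$. For a Borel set $T\subseteq V$, put $v_T=v_V1_{s(T)}$; this does not depend on $V$. We have $v_Vv_W=v_{VW}$ and $v_V^*=v_{V^{-1}}$ for all slices. The norm-closed span of the $v_V$ with $V$ relatively compact contains $A$. We write $p_x=1_{\{x\}}$ and $v_\gamma=v_{\{\gamma\}}$, so that $p_xfp_x=\sum_{\gamma\in G^x_x}f(\gamma)v_\gamma$ for $f\in C_c(G)$.

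Let $\cN$ be the weak$^*$-closed span of the $v_V$ with $V\subseteq\I(G)$. It is a von Neumann algebra whose centre contains $C_0(X)^{**}$, and $v_U\cN v_U^*\subseteq\cN$ for every slice $U$.

\begin{lemma}\label{lem:E}
There is a normal conditional expectation $E\colon A^{**}\to\cN$ such that $E(v_V)=v_{V\cap\I(G)}$ for every slice $V$. It satisfies $E(v_Uav_U^*)=v_UE(a)v_U^*$ for all slices $U$ and all $a\in A^{**}$, and $E(I^{**})\subseteq I^{**}$ for every ideal $I$.
\end{lemma}

\begin{proof}
For a finite Borel partition $\cP$ of $X$, put $E_\cP(a)=\sum_{P\in\cP}1_Pa1_P$. Let $V$ be an open bisection and $g\in C_c(s(V))$. Then $E_\cP(v_Vg)=v_V1_{S_\cP}g$, where $S_\cP$ consists of the $x\in s(V)$ that lie in the same cell as $r(Vx)$. The sets $S_\cP$ decrease under refinement and contain $S=s(V\cap\I(G))$. A compact subset of $s(V)\setminus S$ is covered by finitely many open sets $O$ with $O\cap r(VO)=\varnothing$, so it misses some $S_\cP$. By inner regularity of Radon measures, $1_{S_\cP}\to1_S$ strongly. Thus $E_\cP(v_Vg)\to v_{V\cap\I(G)}g$.

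The $E_\cP$ are completely positive contractions, so they converge point-strongly on $A$ to a completely positive contraction $A\to\cN$. It maps each ideal $I$ into $I^{**}$. Let $E$ be its normal extension. By normality, $E(v_Vg)=v_{V\cap\I(G)}g$ for all $g\in C_0(s(V))^{**}$, which gives the formula for slices. So $E$ is the identity on $\cN$, and hence is a conditional expectation. The identity involving $v_U$ is immediate for $a=v_V$, and follows in general by normality.
\end{proof}

A \emph{point state at $x$} is a state $\psi$ of $A$ whose restriction to $C_0(X)$ is evaluation at $x$. Then $\psi(p_x)=1$, so $\psi(a)=\psi(p_xap_x)$ and $\psi(fa)=f(x)\psi(a)=\psi(af)$ for $f\in C_0(X)$.

\begin{lemma}\label{lem:extreme}
For an ideal $I$, let $\Sigma_I$ be the compact convex set of positive functionals $\omega$ on $A$ such that $\|\omega\|\le1$, $\omega(I)=0$, and $\omega(fa)=\omega(af)$ for $f\in C_0(X)$ and $a\in A$. The nonzero extreme points of $\Sigma_I$ are pure point states. If $\eta$ is a state vanishing on $I$, then $\eta\circ E\in\Sigma_I$.
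\end{lemma}

\begin{proof}
A nonzero extreme point $\psi$ is a state. For $f\in C_0(X,[0,1])$, the functionals $\psi(f\,\cdot)$ and $\psi((1-f)\,\cdot)$ lie in $\Sigma_I$, have sum $\psi$, and have norms $\psi(f)$ and $1-\psi(f)$. So $\psi(f\,\cdot)=\psi(f)\psi$, and $\psi$ is a point state. If $\psi$ is a proper convex combination of two states, then both are point states vanishing on $I$, so both lie in $\Sigma_I$ and equal $\psi$. The last assertion follows from Lemma~\ref{lem:E}, since $\cN$ commutes with $C_0(X)$.
\end{proof}

\section{Exactness and approximately invariant measures}\label{sec:exact}

Ozawa's argument for groups \cite{Oz} evaluates a finite-rank map on group elements to obtain a kernel of finite width. For groupoids this is not available. We instead build a kernel from density matrices of bounded rank, and then take a square root as he does.

\begin{proposition}\label{prop:reiter}
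Suppose that $A$ is exact. Let $K\subseteq G$ be compact and let $\varepsilon>0$. There are a compact set $K'\subseteq G$ and probability measures $m_\gamma$ on $K'\cap G^{r(\gamma)}$, defined whenever $r(\gamma)\in r(K)\cup s(K)$, such that $\|\alpha m_\gamma-m_{\alpha\gamma}\|_1\le\varepsilon$ for all $\alpha\in K$ with $s(\alpha)=r(\gamma)$.
\end{proposition}

\begin{proof}
We may assume that $K=K^{-1}\supseteq r(K)$. Put $S=r^{-1}(r(K))$, and call $\gamma,\gamma'\in S$ \emph{adjacent} if $\gamma'\in K\gamma$. Choose $f_1,\dots,f_n\in C_c(G,[0,1])$, each supported in a bisection, so that at each point of $K$ some $f_k$ equals $1$. Fix a small $\delta>0$. By exactness and Stinespring's theorem, there are contractions $T_k\in M_d$ and $W\colon\ell^2(G)\to\C^d\otimes H$ with $\|W^*(T_k\otimes1)W-f_k\|<\delta$ for all $k$.

Regard $w_\gamma=W\delta_\gamma$ as a Hilbert--Schmidt operator $\C^d\to H$, and put $\rho_\gamma=w_\gamma w_\gamma^*$. Then $\rho_\gamma$ has rank at most $d$ and trace at most $1$. Writing $W$ as a column of contractions $W_1,\dots,W_d$, we have
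\begin{equation}\label{eq:sum}
 \sum_{\gamma\in G}\rho_\gamma=\sum_{t=1}^dW_tW_t^*\le d.
\end{equation}
If $\gamma$ and $\gamma'$ are adjacent, then $\langle f_k\delta_\gamma,\delta_{\gamma'}\rangle=1$ for some $k$. So there is a contraction $T\in M_d$ with $\operatorname{Re}\langle w_\gamma T,w_{\gamma'}\rangle>1-\delta$. Hence $\|w_\gamma T\|_2>1-\delta$ and $\|w_\gamma T-w_{\gamma'}\|_2^2\le2\delta$. It follows that $\Tr\rho_\gamma\ge1-2\delta$ and
\[
 \|\rho_\gamma-\rho_{\gamma'}\|_1\le\Tr\big(w_\gamma(1-TT^*)w_\gamma^*\big)+\|w_\gamma TT^*w_\gamma^*-\rho_{\gamma'}\|_1\le2\delta+2\sqrt{2\delta}\le5\sqrt\delta.
\]

Consider the positive-definite kernel $\kappa(\gamma,\gamma')=\Tr(\rho_\gamma^{1/2}\rho_{\gamma'}^{1/2})\in[0,1]$ on $S$. The Powers--St\o rmer inequality $\|\rho^{1/2}-\sigma^{1/2}\|_2^2\le\|\rho-\sigma\|_1$ shows that $\kappa\ge1-5\sqrt\delta$ on adjacent pairs. Let $P_\gamma$ be the range projection of $\rho_\gamma$. The Cauchy--Schwarz inequality gives $\kappa(\gamma,\gamma')^2\le\Tr(P_\gamma\rho_{\gamma'})$. So \eqref{eq:sum} gives
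\[
 \sum_{\gamma'\in S}\kappa(\gamma,\gamma')^2\le d^2\qquad(\gamma\in S).
\]

Call an operator on $\ell^2(S)$ \emph{sparse} if the number of nonzero entries in its rows and columns is uniformly bounded. The sparse operators form a $^*$-algebra. By the Schur product theorem and the Schur test, the matrix $(\kappa(\gamma,\gamma')^4)$ defines a bounded positive operator $\Theta$. Discarding the entries with $\kappa<t$ changes $\Theta$ by at most $t^2d^2$ in norm, and leaves at most $d^2/t^2$ entries in each row and column. So $\Theta$, and hence $\Theta^{1/2}$, is a norm limit of sparse operators. Choose a sparse $b$ with $\|b-\Theta^{1/2}\|<\delta$, having at most $N$ nonzero entries in each row. For adjacent pairs, including $\gamma'=\gamma$, we have
\[
 1-20\sqrt\delta\le\langle\Theta^{1/2}\delta_\gamma,\Theta^{1/2}\delta_{\gamma'}\rangle\le1.
\]
So if $\delta$ is small enough in terms of $\varepsilon$ alone, the probability measures $n_\gamma=|b\delta_\gamma|^2/\|b\delta_\gamma\|^2$ on $S$ satisfy $\|n_\gamma-n_{\gamma'}\|_1\le\varepsilon$ for adjacent pairs.

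It remains to control the supports. For $\beta\in S$, the set $\{\gamma:n_\gamma(\beta)>0\}$ has at most $N$ elements. Split it into connected components for adjacency, and choose a base point in each. Let $c(\gamma,\beta)$ be the base point of the component of $\gamma$. Then $\gamma c(\gamma,\beta)^{-1}\in K':=K^N$. Let $m_\gamma$ be the image of $n_\gamma$ under $\beta\mapsto\gamma c(\gamma,\beta)^{-1}$. If $\alpha\in K$ and $\beta$ lies in the supports of both $n_\gamma$ and $n_{\alpha\gamma}$, then $c(\gamma,\beta)=c(\alpha\gamma,\beta)$. So $\alpha m_\gamma$ and $m_{\alpha\gamma}$ are the images of $n_\gamma$ and $n_{\alpha\gamma}$ under a single map, and their distance is at most $\varepsilon$.
\end{proof}

Let $Z$ be the space of ultrafilters $z$ on the set $G$ for which $p(z):=\lim_{\gamma\to z}r(\gamma)$ exists in $X$. It is open in the Stone--\v Cech compactification of the discrete set $G$, and $p\colon Z\to X$ is continuous, proper and surjective. For an open bisection $V$, the map $\gamma\mapsto V\gamma$ extends to a homeomorphism $p^{-1}(s(V))\to p^{-1}(r(V))$. These homeomorphisms define an action of $G$ on $Z$.

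\begin{corollary}\label{cor:Z}
Suppose that the conclusion of Proposition~\ref{prop:reiter} holds. For each pair $i=(K,\varepsilon)$, there are a compact set $K'\subseteq G$ and a weak$^*$-continuous map $z\mapsto m^i_z$ from $Z$ to the positive measures of mass at most $1$ on $K'$, with $m^i_z$ supported in $G^{p(z)}$, such that
\[
 m^i_z(G)=1\quad\text{and}\quad\|\alpha m^i_z-m^i_{\alpha z}\|_1\le\varepsilon\qquad(\alpha\in K,\ s(\alpha)=p(z)).
\]
In particular, the action of $G$ on $Z$ is amenable.
\end{corollary}

\begin{proof}
Apply the proposition to a compact neighbourhood of $K$, and put $m_\gamma=0$ where it is not defined. Let $m^i_z$ be the weak$^*$ limit of $m_\gamma$ along $z$. Given $\alpha$ and $z$ as displayed, choose an open bisection $V\ni\alpha$ inside that neighbourhood. Then $\alpha m^i_z-m^i_{\alpha z}$ is the weak$^*$ limit of $Vm_\gamma-m_{V\gamma}$ along $z$, so it has norm at most $\varepsilon$. The other properties pass to the limit directly. Finally, $m^i_z(\{\alpha\})$ is a continuous compactly supported function of the pair $(\alpha,z)$, where $r(\alpha)=p(z)$, because locally it is the integral of a fixed function supported in a bisection. These functions witness amenability.
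\end{proof}

We direct the pairs $i=(K,\varepsilon)$ by increasing $K$ and decreasing $\varepsilon$. The algebra $C_0(Z)\subseteq\ell^\infty(G)$ acts on $\ell^2(G)$ by multiplication, and contains $C_0(X)$. Let $B\subseteq B(\ell^2(G))$ be the $C^*$-algebra generated by $A$ and $C_0(Z)$, and put $\cD=C_0(Z)^{**}\subseteq B^{**}$. For a slice $U$ and $d\in\cD$, write
\[
 U\cdot d=v_Udv_U^*.
\]
If $d$ is a bounded Borel function on $Z$, then $U\cdot d$ is the function $z\mapsto d(U^{-1}z)$ on $p^{-1}(r(U))$, extended by zero. For open $U$ and $d\in C_c(p^{-1}(s(U)))$, this is a calculation on $\ell^2(G)$, and the general case follows by normality.

The norm formula in the next lemma goes back to Christensen and Neshveyev \cite{CN22,CN24}. Exactness is used to identify the norm as the reduced one.

\begin{lemma}\label{lem:fibres}
Suppose that $A$ is exact. Fix $x\in X$, and put $\Gamma=G^x_x$ and $Z_x=p^{-1}(x)$.
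\begin{enumerate}
\item The algebra $C(Z_x)\rtimes_r\Gamma$ is nuclear. There is a homomorphism $\pi_x$ from it to $B^{**}$ with $\pi_x(d|_{Z_x})=dp_x$ for $d\in C_0(Z)$ and $\pi_x(\theta_x(a))=p_xap_x$ for $a\in A$.
\item For every ideal $I$ and every $a\in A$,
\[
 \|\theta_x(a)+I_x\|=\|p_xap_x(1-e_I)\|=\inf_h\|hah+I\|,
\]
where $h$ runs over the functions in $C_c(X,[0,1])$ that equal $1$ near $x$.
\item The point states at $x$ that vanish on $I$ are the states $\varphi\circ\theta_x$, where $\varphi$ is a state of $C^*_r(\Gamma)$ that vanishes on $I_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Gamma$ acts freely on $G^x$, there is a $\Gamma$-equivariant map $G^x\to\Gamma$. Pushing the measures $m^i_z$ forward shows that $\Gamma$ acts amenably on the compact space $Z_x$. So the crossed product is nuclear, and the covariant pair $d|_{Z_x}\mapsto dp_x$, $\gamma\mapsto v_\gamma$ integrates to it.

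(2) Let $t$ be the infimum. The homomorphism $b\mapsto\pi_x(b)(1-e_I)$ annihilates $I_x$, and $\theta_x(hah)=\theta_x(a)$. Hence
\[
 \|p_xap_x(1-e_I)\|\le\|\theta_x(a)+I_x\|\le t.
\]
For each neighbourhood $O$ of $x$, choose an admissible $h_O$ supported in $O$, and a functional $\psi_O$ of norm at most $1$ that vanishes on $I$ and has $\psi_O(h_Oah_O)\ge t$. Let $\psi$ be a weak$^*$ cluster point of the functionals $\psi_O(h_O\cdot h_O)$ as $O$ shrinks. Then $\psi(I)=0$ and $\psi(a)\ge t$. For every admissible $h$ we eventually have $hh_O=h_O$, so $\psi(hah)=\psi(a)$. The admissible functions decrease to $p_x$. Therefore $t\le\psi(a)=\psi(p_xap_x(1-e_I))\le\|p_xap_x(1-e_I)\|$.

(3) A point state $\psi$ at $x$ equals $\varphi\circ\theta_x$ with $\varphi=\psi\circ\pi_x|_{C^*_r(\Gamma)}$. The rest is immediate.
\end{proof}

\section{The ideals of an exact groupoid \texorpdfstring{$C^*$}{C*}-algebra}\label{sec:ideals}

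We can now state the main result.

\begin{theorem}\label{thm:main}
Let $G$ be a locally compact Hausdorff \'etale groupoid such that $C^*_r(G)$ is exact.
\begin{enumerate}
\item The map $I\mapsto(I_x)_{x\in X}$ is an order isomorphism from the lattice of ideals of $C^*_r(G)$ onto the set of invariant upper semicontinuous families of ideals. Its inverse is $\J\mapsto I(\J)$.
\item Every ideal is an intersection of ideals $\Ind_xQ$ with $x\in X$ and $Q\in\Prim C^*_r(G^x_x)$. If $G$ is second-countable, then every primitive ideal is of the form $\Ind_xQ$.
\end{enumerate}
\end{theorem}

We assume that $A$ is exact up to and including Corollary~\ref{cor:sandwich}. The central step is to show that $e_I\in\cN$ for every ideal $I$. For this we need approximately invariant measures on the orbits whose coefficients commute with $\cN$. Put
\[
 \cA=\cD\cap\cN'.
\]
This abelian von Neumann algebra contains $C_0(X)^{**}$. Since slices normalise both $\cD$ and $\cN$, we have $U\cdot\cA\subseteq\cA$ for every slice $U$.

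For a slice $V$, let $\widehat V$ be the set of elements of $G$ that have the same range and source as some element of $V$. For slices $V$ and $W$, the set $V\cap\widehat W$ is a slice. Let $[V,W]=[W,V]\in C_0(X)^{**}$ be the characteristic function of $r(V\cap\widehat W)$. A finite list $(V_k)$ of slices is \emph{separated} if the sets $\widehat V_k$ are disjoint. In that case $(UV_k)$ is separated, and the projections $[U,V_k]$ are mutually orthogonal, for every slice $U$.

\begin{lemma}\label{lem:means}
For each $i$ there are a map $\mu_i$ from slices to $\cA_+$ and a separated list $(W_k)$, depending on $i$, with the following properties.
\begin{enumerate}
\item We have $\sum_k\mu_i(W_k)\le1$, and $\mu_i(V)=\sum_k[V,W_k]\mu_i(W_k)$ for every slice $V$.
\item For every relatively compact slice $U$, eventually $\sum_kU\cdot\mu_i(W_k)=v_Uv_U^*$.
\item For every relatively compact slice $U$, the elements
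\[
 D_i=\sum_k|U\cdot\mu_i(W_k)-\mu_i(UW_k)|
\]
converge to $0$ in the weak$^*$ topology.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i=(K,\varepsilon)$, and let $K'$ be as in Corollary~\ref{cor:Z}. Cover $K'$ by finitely many open bisections $B_k$, and put $W_k=B_k\setminus\bigcup_{l<k}\widehat B_l$. This list is separated, and the sets $\widehat W_k$ cover $K'$.

For a slice $V$, define $M_i(V)(z)=m^i_z(\widehat V)$. This is a Borel function on $Z$, as one sees by splitting $K'\cap\widehat V$ into finitely many slices. So $M_i(V)\in\cD$. Properties (1) and (2) hold for $M_i$ by construction. If $U\subseteq K$ is a slice and $(V_k)$ is any separated list, then Corollary~\ref{cor:Z} gives
\begin{equation}\label{eq:M}
 \sum_k|U\cdot M_i(V_k)-M_i(UV_k)|\le\varepsilon.
\end{equation}

Choose a normal conditional expectation $\EE\colon\cD\to\cA$. One exists for any unital inclusion of abelian von Neumann algebras: apply the Radon--Nikodym theorem to a maximal family of normal states of $\cD$ whose restrictions to $\cA$ have orthogonal supports. Put $\mu_i=\EE\circ M_i$. Properties (1) and (2) follow from $\cA$-linearity.

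The expectation $\EE$ need not be equivariant, so (3) needs an argument. Consider any net of the form $F_i=\sum_ks_kM_i(V_k)$, where the separated list $(V_k)$ and the contractions $s_k\in\cA$ may depend on $i$. Then $\|F_i\|\le1$. We claim that
\begin{equation}\label{eq:claim}
 \EE(F_i)-F_i\to0\quad\text{weak}^*.
\end{equation}
Let $T\subseteq\I(G)$ be a relatively compact slice. Then $T\cdot s_k=s_kv_Tv_T^*$, because $s_k\in\cN'$, and $M_i(TV_k)=M_i(V_k)v_Tv_T^*$, by the definition of $M_i$. So \eqref{eq:M} gives $\|T\cdot F_i-F_iv_Tv_T^*\|\to0$. Hence each weak$^*$ cluster point of $(F_i)$ commutes with $v_T$. These $v_T$ generate $\cN$, so every cluster point lies in $\cA$. As $\EE$ is normal, \eqref{eq:claim} follows.

Now fix $U$ as in (3). Choose self-adjoint contractions $s_k\in\cA v_Uv_U^*$ such that $D_i=\sum_ks_k\big(U\cdot\mu_i(W_k)-\mu_i(UW_k)\big)$, and put
\[
 F_i=\sum_k(U^{-1}\cdot s_k)M_i(W_k),\qquad F_i'=\sum_ks_kM_i(UW_k).
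\]
Then
\[
 D_i=U\cdot\EE(F_i)-\EE(F_i')=U\cdot\big(\EE(F_i)-F_i\big)+\big(U\cdot F_i-F_i'\big)+\big(F_i'-\EE(F_i')\big).
\]
The middle term tends to $0$ in norm by \eqref{eq:M}, and the other two tend to $0$ by \eqref{eq:claim}.
\end{proof}

\begin{proposition}\label{prop:key}
For every ideal $I$ of $A$, we have $E(e_I)=e_I$.
\end{proposition}

\begin{proof}
Put $e=E(e_I)$. By Lemma~\ref{lem:E}, $e=ee_I$, and applying $E$ gives $e=e^2$. So $e$ is a projection below $e_I$. For every slice $U$ we have $v_Uev_U^*=E(e_Iv_Uv_U^*)=ev_Uv_U^*$, so $e$ is central in $A^{**}$. Put $q=1-e$. If $0\le a\le e_I$, then $0\le E(a)\le e$; hence $E(I^{**})q=0$. It suffices to prove that $Iq=0$.

Represent $B^{**}$ faithfully and normally on a Hilbert space $H$, and fix a unit vector $\xi\in qH$. With $\mu_i$ and $(W_k)$ as in Lemma~\ref{lem:means}, put $v_k=v_{W_k}$, $w_k=\mu_i(W_k)^{1/2}$ and $\xi_k=v_k^*w_k\xi$. Since $E$ is completely positive,
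\[
 \omega_i(a)=\sum_{k,l}\langle E(v_k^*av_l)\xi_l,\xi_k\rangle
\]
defines a positive functional on $A^{**}$. We have $\xi_l=(W_l^{-1}\cdot w_l)\,q\,v_l^*\xi$, and $W_l^{-1}\cdot w_l\in\cA$ commutes with $\cN$. So $E(I^{**})\xi_l=0$, and therefore $\omega_i(I)=0$.

For a slice $U$, the formula for $E$ gives $v_kE(v_k^*v_Uv_l)v_l^*=[W_k,UW_l]\,v_U$. Taking $U=X$ shows that $\omega_i(1)\le1$. In general it shows that $\omega_i(v_U)=\langle\kappa_iv_U\xi,\xi\rangle$, where
\[
 \kappa_i=\sum_{k,l}w_k[W_k,UW_l]\,(U\cdot w_l)=\sum_l\mu_i(UW_l)^{1/2}\big(U\cdot\mu_i(W_l)\big)^{1/2}.
\]
The second equality uses Lemma~\ref{lem:means}(1), and the orthogonality of the projections $[W_k,UW_l]$ for fixed $l$.

Suppose that $U$ is relatively compact. Since $|\sqrt{st}-t|\le|s-t|$ for $s,t\ge0$, Lemma~\ref{lem:means}(2) gives $|\kappa_i-v_Uv_U^*|\le D_i$ eventually. Hence
\[
 |\omega_i(v_U)-\langle v_U\xi,\xi\rangle|\le\langle D_iv_U\xi,v_U\xi\rangle^{1/2}\langle D_i\xi,\xi\rangle^{1/2}\longrightarrow0.
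\]
The $\omega_i$ are contractive, so $\omega_i(a)\to\langle a\xi,\xi\rangle$ for all $a\in A$. Thus $\langle a\xi,\xi\rangle=0$ for all $a\in I$ and $\xi\in qH$, and $Iq=0$.
\end{proof}

\begin{corollary}\label{cor:separate}
If $I$ and $I'$ are ideals with $I'\not\subseteq I$, then some pure point state vanishes on $I$ but not on $I'$.
\end{corollary}

\begin{proof}
Choose a state $\eta$ that vanishes on $I$ but not on $I'$. Then $\eta\circ E\in\Sigma_I$, and $\eta(E(e_{I'}))=\eta(e_{I'})>0$. So $\eta\circ E$ does not vanish on $I'$. Now apply the Krein--Milman theorem and Lemma~\ref{lem:extreme}.
\end{proof}

To see which families occur, we apply this corollary to an auxiliary groupoid that records the ways of approaching a unit. Below, $\limsup_{y\to x}$ means the infimum, over neighbourhoods of $x$, of the supremum over the whole neighbourhood.

\begin{proposition}\label{prop:onto}
Let $\J$ be an invariant family, let $x\in X$, and let $L$ be an ideal of $C^*_r(G^x_x)$. Suppose that
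\[
 \limsup_{y\to x}\|\theta_y(f)+J_y\|\le\|\theta_x(f)+L\|
\]
for all self-adjoint $f\in C_c(G)$. Then $L\subseteq I(\J)_x$.
\end{proposition}

\begin{proof}
Put $I=I(\J)$ and $\Gamma=G^x_x$. Let $\widetilde A$ be the closure in $B(\ell^2(G))$ of the convolution algebra of all bounded, not necessarily continuous, functions on $G$ that vanish off compact sets. Then $A\subseteq\widetilde A\subseteq B$. The compressions $\theta_y$ map $\widetilde A$ into $C^*_r(G^y_y)$, and \eqref{eq:conj} remains valid. So
\[
 \widetilde I=\{a\in\widetilde A:\theta_y(a^*a)\in J_y\text{ for all }y\}
\]
is an ideal of $\widetilde A$, and $\widetilde I\cap A=I$. On the $C^*$-subalgebra generated by the functions supported in $\I(G)$, every $\theta_y$ is a homomorphism. An injective homomorphism is isometric, so each such function $g$ satisfies
\begin{equation}\label{eq:iso-norm}
 \|g+\widetilde I\|=\sup_y\|\theta_y(g)+J_y\|.
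\end{equation}

Let $Y$ be the compact space of ultrafilters on the set $X$ that converge to $x$. The group $\Gamma$ acts on $Y$ through bisections, and $r$ induces an equivariant continuous surjection $Z_x\to Y$. So $C=C(Y)\rtimes_r\Gamma$ is a subalgebra of $C(Z_x)\rtimes_r\Gamma$, and is exact. For a relatively compact $T\subseteq X$, let $\chi_T\in\widetilde A$ be its characteristic function, and let $\bar\chi_T\in C(Y)$ be the characteristic function of $\{u\in Y:T\in u\}$. Then $\pi_x(\bar\chi_T)=\chi_Tp_x$. It follows that $\pi_x(C)\subseteq\widetilde A^{**}$, so $\pi(c)=\pi_x(c)(1-e_{\widetilde I})$ defines a homomorphism on $C$.

Let $\psi$ be a point state of $C=C^*_r(\Gamma\ltimes Y)$, at $u\in Y$ say, that vanishes on $\ker\pi$. Fix a self-adjoint $f\in C_c(G)$ and a relatively compact neighbourhood $O$ of $x$. The graph on $X$ that joins $s(\gamma)$ to $r(\gamma)$ for $\gamma\in\supp(f)\setminus\I(G)$ has bounded degree. So it has a proper colouring with finitely many colours. One colour class belongs to $u$; let $T\in u$ be its intersection with $O$. Then $\chi_Tf\chi_T$ is supported in $\I(G)$, and \eqref{eq:iso-norm} gives
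\begin{align*}
 |\psi(\theta_x(f))|&=|\psi(\bar\chi_T\theta_x(f)\bar\chi_T)|\le\|p_x\chi_Tf\chi_Tp_x(1-e_{\widetilde I})\|\\
 &\le\|\chi_Tf\chi_T+\widetilde I\|\le\sup_{y\in O}\|\theta_y(f)+J_y\|.
\end{align*}
Hence $|\psi(\theta_x(f))|\le\|\theta_x(f)+L\|$, and by density $\psi(L)=0$.

The ideal of $C$ generated by $L$ is the closed span of $C(Y)LC(Y)$, so the point state $\psi$ vanishes on it too. Corollary~\ref{cor:separate}, applied to $\Gamma\ltimes Y$, now gives $L\subseteq\ker\pi$. That is, $\pi_x(L)\subseteq A^{**}\cap\widetilde I^{**}$. This intersection is $I^{**}$, because the injection $A/I\to\widetilde A/\widetilde I$ induces an injection of biduals. By Lemma~\ref{lem:fibres}(2), $L\subseteq I_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let $I$ be an ideal. Its fibres form an invariant family. A function that equals $1$ near $x$ also equals $1$ near every point close to $x$, so the family is upper semicontinuous by Lemma~\ref{lem:fibres}(2). The ideal $I'=I((I_x)_x)$ contains $I$ and has the same fibres. By Lemma~\ref{lem:fibres}(3), the same point states vanish on $I$ and on $I'$. So $I=I'$ by Corollary~\ref{cor:separate}.

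Conversely, let $\J$ be invariant and upper semicontinuous. Proposition~\ref{prop:onto} with $L=J_x$ gives $J_x\subseteq I(\J)_x$, and the reverse inclusion always holds. Both maps preserve inclusions.

(2) A pure point state $\psi$ equals $\varphi\circ\theta_x$ for a state $\varphi$, which is pure because $\theta_x$ has dense range. Let $Q$ be the kernel of the GNS representation of $\varphi$. An ideal $I$ is annihilated by $\psi$ if and only if $I_x\subseteq Q$. So the GNS representation of $\psi$ has kernel $\Ind_xQ$. The first assertion now follows from Corollary~\ref{cor:separate}.

Suppose that $G$ is second-countable, and let $P$ be the kernel of the GNS representation of a pure state $\eta$. Since $\Prim A$ is second-countable, there are ideals $I_1,I_2,\ldots\not\subseteq P$ such that every ideal not contained in $P$ contains some $I_n$. By irreducibility $\eta(e_{I_n})=1$. So $\omega=\eta\circ E\in\Sigma_P$ satisfies $\omega(e_{I_n})=1$ for all $n$, by Proposition~\ref{prop:key}. By Choquet's theorem, $\omega$ is the barycentre of a probability measure on the extreme points of the metrisable set $\Sigma_P$. Each $e_{I_n}$ is the limit of an increasing sequence in $A$, so almost every extreme point $\psi$ satisfies $\psi(e_{I_n})=1$ for all $n$. Such a $\psi$ is a pure point state. The kernel of its GNS representation contains $P$ and contains no $I_n$, so it equals $P$.
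\end{proof}

The same ideas give the topology on the primitive ideal space. The next statement should be compared with \cite[Theorem~A]{CN25}, which is phrased using Fell's topology on subgroup--representation pairs, and which assumes amenability and local polynomial growth.

\begin{corollary}\label{cor:topology}
Let $\Omega$ be a conjugation-invariant set of pairs $(y,R)$ with $y\in X$ and $R\in\Prim C^*_r(G^y_y)$. Let $\mathcal S$ be the weak$^*$ closure of the set of states $\varphi\circ\theta_y$ such that $\varphi(R)=0$ for some $(y,R)\in\Omega$. Let $L_x$ be the largest ideal of $C^*_r(G^x_x)$ annihilated by every state $\varphi$ with $\varphi\circ\theta_x\in\mathcal S$. Then a primitive ideal $\Ind_xQ$ lies in the closure of $\{\Ind_yR:(y,R)\in\Omega\}$ if and only if $L_x\subseteq Q$.
\end{corollary}

\begin{proof}
Put $J_y=\bigcap_{(y,R)\in\Omega}R$. Then $I=I(\J)$ is the intersection of the ideals $\Ind_yR$, so we must show that $I_x=L_x$. The elements of $\mathcal S$ vanish on $I$, so $I_x\subseteq L_x$. Let $f\in C_c(G)$ be self-adjoint, and suppose that $t=\limsup_{y\to x}\|\theta_y(f)+J_y\|$ is positive. There is a net of point states in $\mathcal S$, at units tending to $x$, whose values on $f$ tend to $t$ in modulus. A cluster point is a point state at $x$ that lies in $\mathcal S$. Hence $t\le\|\theta_x(f)+L_x\|$, and Proposition~\ref{prop:onto} applies.
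\end{proof}

We next relate the theorem to the triples of \cite{BCS}.

\begin{corollary}\label{cor:sandwich}
If $C^*_r(G)$ is exact, then $G$ is inner-exact, and the sandwich sets of an ideal $I$ are
\[
 U_I=\{x:I_x=C^*_r(G^x_x)\}\quad\text{and}\quad V_I=\{x:I_x\ne0\}.
\]
So the triples $(U,V,J)$ with given $U\subseteq V$ correspond to the invariant upper semicontinuous families that are everything on $U$, zero off $V$, and proper and nonzero on $V\setminus U$.
\end{corollary}

\begin{proof}
Let $U$ be open and invariant. Both $A_U$ and the kernel of $A\to C^*_r(G|_{X\setminus U})$ have full fibres on $U$ and zero fibres elsewhere, so they coincide. If $x\in U_I$, then $1\in I_x$. If $x\notin U_I$, then $\|g+I\|\ge|g(x)|$ for $g\in C_0(X)$, so $\|1+I_x\|=1$ by Lemma~\ref{lem:fibres}(2). The formula for $V_I$ holds because the canonical trace on $C^*_r(G^x_x)$ is faithful and sends $\theta_x(a)$ to $j(a)(x)$.
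\end{proof}

We finish the section by showing that exactness is the right hypothesis. Say that $G$ is \emph{amenable at infinity} if it acts amenably on a locally compact Hausdorff space, not necessarily second-countable, with proper surjective anchor map. We use the theorem of Roe and Willett \cite{RW}: if a bounded-geometry metric space lacks property~A, then its uniform Roe algebra contains a noncompact \emph{ghost}, that is, a noncompact operator whose matrix entries tend to zero at infinity.

\begin{theorem}\label{thm:converse}
For a locally compact Hausdorff \'etale groupoid $G$, the following are equivalent.
\begin{enumerate}
\item The algebra $C^*_r(G)$ is exact.
\item The groupoid $G$ is amenable at infinity.
\item For every locally compact Hausdorff $G$-space $Y$, the ideals of $C^*_r(G\ltimes Y)$ are determined by their isotropy fibres.
\end{enumerate}
\end{theorem}

\begin{proof}
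Proposition~\ref{prop:reiter} and Corollary~\ref{cor:Z} show that (1) implies (2). Suppose that $Z'$ witnesses (2). For any $Y$, the action on $Y\times_XZ'$ is amenable, and the projection onto $Y$ is proper and surjective. So $C^*_r(G\ltimes Y)$ embeds in a nuclear algebra, and is exact. This gives (1), and gives (3) by Theorem~\ref{thm:main}.

Now suppose that (2) fails. By Corollary~\ref{cor:Z}, the conclusion of Proposition~\ref{prop:reiter} fails for some $K=K^{-1}\supseteq r(K)$ and some $\varepsilon$. Use the adjacency relation from its proof, which has bounded degree. By Tychonoff's theorem, for each $n$ there is a finite connected set $F_n\subseteq r^{-1}(r(K))$ on which no probability measures $m_\gamma$ on $K^n\cap G^{r(\gamma)}$ satisfy the required inequalities.

Let $F$ be the coarse disjoint union of the graphs $F_n\times\{n\}$. If $F$ had property~A, there would be $R$ and probability measures $n_\gamma$, supported in the $R$-balls about the points $\gamma\in F$, with $\|n_\gamma-n_{\gamma'}\|_1\le\varepsilon$ for adjacent points. For large $n$, their images under $\beta\mapsto\gamma\beta^{-1}$ would contradict the choice of $F_n$. So there is a noncompact ghost $T$ on $\ell^2(F)$. Each finite-propagation operator differs from its block-diagonal part by a finite-rank operator. We may therefore assume that $T$ is a norm limit of block-diagonal finite-propagation operators.

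Construct $Y$ as we constructed $Z$, using ultrafilters on $Y_0=G\times\N$, where $G$ acts on the first coordinate. Then $Y_0$ is a dense open invariant subset of $Y$, and $C^*_r(G\ltimes Y)$ acts faithfully on $\ell^2(Y_0)$. It contains the block-diagonal finite-propagation operators on $\ell^2(F)$, and hence contains $T$. Let $I$ be the dynamical ideal of $Y_0$, and let $I'$ be the kernel of restriction to $Y\setminus Y_0$. These ideals have the same fibres. But $I$ consists of compact operators, while $T\in I'$ because $T$ is a ghost. So (3) fails.
\end{proof}

\section{Joint effectiveness and the obstruction ideal}\label{sec:obstruction}

When $A$ is exact, Corollary~\ref{cor:sandwich} identifies the smallest dynamical ideal that contains all purely non-dynamical ideals. It is $A_V$, where $V$ is the set of units $x$ such that some invariant upper semicontinuous family of proper ideals has $J_x\ne0$. In this section we give a dynamical bound for this ideal, for which exactness of $A$ is not needed.

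Following \cite{BCS}, we call $G$ \emph{jointly effective at $x$} if, whenever $B_1,\dots,B_n\subseteq G\setminus X$ are open bisections that meet $G^x_x$, some $y\in\bigcap_ks(B_k)$ satisfies $r(B_ky)\ne y$ for all $k$. By shrinking the bisections, we can take $y$ in any given neighbourhood of $x$.

Let $\mathcal O$ be the set of units at which $G$ is not jointly effective. It is invariant, since we can conjugate the $B_k$ by a bisection. It is also open: if $B_1,\dots,B_n$ witness that $x\in\mathcal O$, and $y\in\bigcap_ks(B_k)$, then those $B_k$ that fix $y$, restricted to a small neighbourhood of $y$, witness that $y\in\mathcal O$.

If $G$ is jointly effective where it is effective, then $A_{\mathcal O}$ is the obstruction ideal of \cite{BCS}. So the next result contains \cite[Theorem~4.12]{BCS}. The proof of (1) uses states in the manner of Archbold and Spielberg \cite{AS}, and the averaging in (2) is close to an argument of Neshveyev and Schwartz for singular ideals \cite{NS}.

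\begin{theorem}\label{thm:obstruction}
Let $G$ be a locally compact Hausdorff \'etale groupoid. Suppose that $A_{\mathcal O}$ is the kernel of $A\to C^*_r(G|_{X\setminus\mathcal O})$, as holds if $G$ is inner-exact.
\begin{enumerate}
\item Every purely non-dynamical ideal is contained in $A_{\mathcal O}$.
\item If all isotropy groups are amenable and torsion-free, then some purely non-dynamical ideal $I$ has $V_I=\mathcal O$. So $A_{\mathcal O}$ is the smallest dynamical ideal with the property in \textup{(1)}.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $I$ be purely non-dynamical, and fix $x\notin\mathcal O$. Since $C_0(X)$ embeds in $A/I$, for each $y$ there is a point state $\psi_y$ at $y$ that vanishes on $I$. It annihilates every $f\in C_c(G)$ whose support misses $G^y_y$.

Let $f_1,\dots,f_n\in C_c(G)$ be supported in open bisections contained in $G\setminus X$. If $\supp(f_k)$ misses $G^x_x$, then by compactness it misses $G^y_y$ for all $y$ near $x$. Applying joint effectiveness to the remaining bisections, we find $y$ arbitrarily close to $x$ with $\psi_y(f_k)=0$ for all $k$. So the state $\tau_x(a)=j(a)(x)$ is a weak$^*$ limit of states $\psi_y$, and vanishes on $I$. Thus $V_I\subseteq\mathcal O$, and $I$ lies in the kernel of $A\to C^*_r(G|_{X\setminus\mathcal O})$.

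(2) By amenability, the trivial character of $G^y_y$ is a state of $C^*_r(G^y_y)$. Compose it with $\theta_y$, and take the direct sum of the GNS representations over one $y$ in each orbit. We obtain a representation $\sigma$ of $A$ on $\ell^2(X)$ with $\sigma(f)\delta_y=\sum_{\gamma\in G_y}f(\gamma)\delta_{r(\gamma)}$. Its kernel $I$ is purely non-dynamical.

Let $B_1,\dots,B_n$ witness that $x\in\mathcal O$, with $\gamma_k\in B_k\cap G^x_x$. Fix $N>n$. For $1\le t\le N$, choose $g_{k,t}\in C_c(B_k^t)$ equal to $1$ near $\gamma_k^t$, and put $f_k=\frac1N\sum_tg_{k,t}$. Every $y$ near $x$ is fixed by some $B_k$, and then $\sigma(f_k^*f_k)\delta_y=\delta_y$. So $\sigma(\sum_kf_k^*f_k)\ge\sigma(h)$ for some $h\in C_c(X,[0,1])$ with $h(x)=1$. If $x\notin V_I$, then $\tau_x$ factors through $\sigma$, and so $\sum_k\tau_x(f_k^*f_k)\ge1$. But $\gamma_k$ has infinite order, so this sum equals $n/N<1$. Hence $V_I=\mathcal O$. A dynamical ideal $A_U$ that contains $I$ has $U\supseteq V_I$, which proves minimality.
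\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Inner-exactness is not enough}
Theorem~\ref{thm:main} does not extend to all the groupoids considered in \cite[Theorem~3.7]{BCS}. Let $\Gamma$ be a finitely generated non-exact group \cite{Osa}. It lacks property~A, so by \cite{RW} there is a noncompact ghost $T\in C(\beta\Gamma)\rtimes_r\Gamma$.

Let $N$ be the abelian group of subsets of $\Gamma$ under symmetric difference, with $\Gamma$ acting by translation. Then $\beta\Gamma$ is a closed invariant subset of the dual group $\widehat N$. Let $Y$ be a minimal closed invariant subset of $\beta\Gamma$. The action of $\Gamma$ on $Y$ is free, by the colouring argument used in Proposition~\ref{prop:onto}. Put $G=(N\rtimes\Gamma)\ltimes Y$, with $N$ acting trivially on $Y$. This groupoid is minimal, hence inner-exact, and all its isotropy groups equal $N$. We have
\[
 C^*_r(G)=C(Y\times\widehat N)\rtimes_r\Gamma,
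\]
and $\theta_y$ is the canonical expectation onto $C(Y\times\widehat N)$ followed by evaluation at $y$.

In the quotient $C(Y\times\beta\Gamma)\rtimes_r\Gamma$, let $I$ be the ideal generated by $c_0(\Gamma)$, and let $I'$ be the kernel of restriction to $Y\times(\beta\Gamma\setminus\Gamma)$. Then $T\in I'$. But $T\notin I$, because $c_0(\Gamma)$ contains an approximate unit for $I$ and $T$ is not compact. So the preimages of $I$ and $I'$ in $C^*_r(G)$ are distinct. At every $y$, both have as fibre the ideal of functions on $\widehat N$ that vanish on $\beta\Gamma\setminus\Gamma$.

\subsection{Torsion and the obstruction ideal}
Torsion-freeness cannot be dropped from Theorem~\ref{thm:obstruction}(2). Let $\Gamma=(\Z/2\Z)^2$, with subgroups $S_1,S_2,S_3$ of order two. Let $X$ be the one-point compactification of $\N\times\bigsqcup_k\Gamma/S_k$. Over each two-point orbit, $\Gamma\ltimes X$ is the product of a pair groupoid and some $S_k$. Enlarge this factor $S_k$ to the alternating group $A_5$, and declare the new arrows to be isolated. The result is an amenable Hausdorff \'etale groupoid $G$ with finite isotropy groups. Every unit is fixed by a nontrivial element of $\Gamma$, so $\mathcal O=X$.

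Let $I$ be purely non-dynamical. For each isolated unit $y$, the fibre $I_y$ is proper, so some irreducible representation of $A_5$ annihilates it. Since $A_5$ is simple and nonabelian, an involution cannot act as $-1$. So this representation has a unit vector fixed by the relevant $S_k$. We obtain point states that vanish on $I$. As $y\to\infty$ with $k$ fixed, they converge to $\varphi_k\circ\theta_\infty$, where $\varphi_k$ is the average of the two characters of $\Gamma$ that are trivial on $S_k$. Every character of $\Gamma$ is trivial on some $S_k$, so $I_\infty=0$. Thus every purely non-dynamical ideal lies in $A_{X\setminus\{\infty\}}$, which is strictly smaller than $A_{\mathcal O}$.

\end{document}
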